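# Quantal Response Equilibria: Polynomial-Time Algorithms and Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a logit equilibrium, the most widely used form of quantal response equilibrium, players act independently and choose each action with probability proportional to $\exp(\lambda\cdot\text{payoff})$. We prove that for every fixed rationality parameter $\lambda$ and number of players $m$, a logit equilibrium of any normal-form game with payoffs in $[0,1]$ can be computed **in polynomial time, to exponential precision**. A randomized algorithm reaches error $\epsilon$ in time $(m\lambda\log(2/\epsilon))^{O(m\lambda^2)}$ times a fixed polynomial in the input size, and it can optimize welfare over the equilibria. By comparison, smooth Nash equilibria, which were introduced as a tractable relative of logit equilibria, are PPAD-hard already at inverse-polynomial error.

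The algorithm rests on two facts that hold for any number of actions. First, stochastic fictitious play comes close to *every* equilibrium of *every* game with inverse-polynomial probability. Second, near any equilibrium the fixed-point equations reduce exactly to $O(m\lambda^2)$ analytic equations. The first fact also gives a fully polynomial randomized approximation scheme for every noise distribution of bounded hazard rate. The linear dependence of the exponent on $m$ is necessary, and under the Exponential Time Hypothesis for PPAD so is its essentially quadratic dependence on $\lambda$.

## 1 Introduction

Nash equilibrium is the basic prediction of game theory for players who act independently. Finding one is PPAD-complete, even in two-player games and at inverse-polynomial accuracy [DGP09, CDT09]. Correlated equilibria can be found efficiently, but playing them requires a correlating device.

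This led Daskalakis, Golowich, Haghtalab and Shetty [DGHS24] to look for a solution concept that keeps independent play, has behavioral support, and can be computed. In their *$\sigma$-smooth Nash equilibria*, a player with $n$ actions competes only against strategies whose probabilities are at most $1/(\sigma n)$. These equilibria are tractable when $\sigma$, the error $\epsilon$ and the number of players are constants. The running time is exponential in $1/\epsilon$, however, and the problem is PPAD-hard for $\sigma=1/6$ and $\epsilon=n^{-c}$.

**Quantal response equilibria.** The behavioral case for smooth equilibria rests on an older concept. In a *quantal response equilibrium* (QRE) [MP95], each player best-responds to a privately perturbed version of her expected payoffs. Extreme-value noise gives the *logit equilibrium*, whose parameter $\lambda$ measures how sharply players react to payoff differences. It is a standard model in experimental economics [GHP16]. It is also the Nash equilibrium of the entropy-regularized game, and so is a common target in multi-agent learning.

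The paper [DGHS24] gives no algorithm for QRE, observes that it seems to lack a natural notion of approximation, and asks about smoothness measured by KL divergence. We show that logit equilibrium is itself tractable, in a much stronger sense than smooth Nash equilibrium. We use a demanding notion of error: every action's probability must be within a factor $e^{\pm\epsilon}$ of what the response rule prescribes.

**Our contributions.** Let $G$ be an $m$-player game with payoffs in $[0,1]$ and encoding length $|G|$.

- For all fixed $m$ and $\lambda$, an $\epsilon$-approximate logit equilibrium can be found deterministically in time polynomial in $|G|$ and $\log(1/\epsilon)$. With randomization, the time is
$$(m\lambda\log(2/\epsilon))^{O(m\lambda^2)}\cdot\mathrm{poly}(|G|).$$
The output can be made to match the welfare of the best logit equilibrium up to $\epsilon$ (Theorem 5.1). For Nash equilibria, welfare optimization is NP-hard [GZ89].
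- For every logit equilibrium $x^\star$, the strategies of stochastic fictitious play after $T$ rounds are within KL divergence $m\lambda^2/(4T)$ of $x^\star$ with probability at least $\frac14(e^2T)^{-m\lambda^2/4}$. A similar bound holds for all noise of bounded hazard rate (Theorem 4.1). Restarting this classical dynamics is therefore a fully polynomial approximation scheme (Corollary 4.3).
- Under the Exponential Time Hypothesis (ETH) for PPAD, the power $2$ of $\lambda$ in the exponent cannot be lowered. For two players, the boundary of polynomial time lies at $\lambda=(\log n)^{1/2\pm o(1)}$ (Theorem 6.1).

| Concept | Upper bound | Lower bounds |
|---|---|---|
| Smooth Nash, constant $m,\sigma$ [DGHS24] | polynomial for constant $\epsilon$ | PPAD-hard for $\epsilon=n^{-c}$ |
| Logit equilibrium | $(m\lambda\log\frac2\epsilon)^{O(m\lambda^2)}\mathrm{poly}(\lvert G\rvert)$ | $2^{\lambda^{2-o(1)}}$ under ETH for PPAD; $2^{\Omega(m)}$ queries |
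| QRE, hazard rate at most $\lambda$ | $(m\lambda/\epsilon)^{O(m\lambda^4)}\mathrm{poly}(\lvert G\rvert)$ | contains the logit case |

*Table 1: Summary of results. The upper bounds in the last two rows are randomized. The last row counts an evaluation of the response function as one step.*

### 1.1 Connections to Earlier Work

**Algorithms for QRE.** The usual numerical method follows a path of equilibria from $\lambda=0$ [Tur05], with no polynomial guarantee. Efficient algorithms are known for zero-sum games [CWC21], for potential games [CCC22], and for a risk-averse variant in a range of parameters [MPS24]. For small enough $\lambda$ the response map is a contraction. When $\lambda$ grows polynomially with $n$, logit equilibria approximate Nash equilibria and inherit their PPAD-hardness; [MCLA21] uses a reduction of this kind. To our knowledge, not even a fully polynomial approximation scheme was known for general games and arbitrary fixed $\lambda$.

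**Sampling.** The algorithms of [LMM03, BBP17, DGHS24] observe that a few samples from an equilibrium describe it approximately, and enumerate the possible samples. This idea adapts to logit equilibria, at a cost exponential in $1/\epsilon$. Our analysis of fictitious play starts from the same observation. The saving comes from drawing each sample from the current estimate of the equilibrium, so that later samples become cheaper to guess. The resulting sum is analogous to the logarithmic redundancy of predictive codes [Ris84]. For Nash equilibria, enumeration is essentially optimal under ETH for PPAD [Rub16, Gol26].

**Learning dynamics.** Stochastic fictitious play [FK93, FL95] converges in zero-sum games, potential games and some other classes [HS02]. In general it can cycle, and it converges to an unstable equilibrium with probability zero [BH99]. Theorem 4.1 is consistent with this, since its bound tends to zero, but it shows that the decay is only polynomial. Random restarts appear in regret testing [FY06], and the bounded hazard rate condition appears in the bandit algorithms of [ALT15].

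**Low-rank methods.** Approximation algorithms for dense problems often split off a few large singular values [FrK99], and related ideas approximate Nash equilibria of games of low rank or low approximate rank [KT10, ALSV13]. We assume nothing about rank, and we solve for the remaining directions exactly. This step is a quantitative form of the classical Lyapunov–Schmidt reduction [GS85]. Replacing smooth maps by polynomials in order to use real algebraic geometry follows Yomdin [Yom83].

**Organization.** Section 3 defines approximate QRE and presents the dimension reduction. Section 4 analyzes fictitious play, Section 5 gives the main algorithm, Section 6 gives lower bounds, and Section 7 lists open problems. Full proofs are in the appendices.

## 2 Preliminaries

A game $G$ has $m\ge2$ players, $n\ge2$ actions per player, and rational payoff tables $A_1,\dots,A_m:[n]^m\to[0,1]$. Let $\Delta^n$ be the set of distributions on $[n]$. We identify a profile $x\in(\Delta^n)^m$ with the corresponding product distribution, and write $A(x)$ for the multilinear extension of a table $A$. Player $j$'s payoff vector is $u_j(x)=(A_j(a,x_{-j}))_{a\in[n]}$, and $u(x)=(u_1(x),\dots,u_m(x))$.

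A profile is a *$\gamma$-approximate Nash equilibrium* if no player gains more than $\gamma$ by deviating. It is a *weak $\gamma$-approximate $\sigma$-smooth Nash equilibrium* if this holds for all deviations $y$ with $\max_a y(a)\le1/(\sigma n)$.

Throughout, $\|\cdot\|$ is the $\ell_\infty$ norm or the operator norm it induces. Pinsker's inequality gives
$$\|u(x)-u(y)\|\le \mathrm{TV}(x,y)\le\sqrt{\mathrm{KL}(x\|y)/2},\qquad \mathrm{KL}(x\|y)=\sum_j\mathrm{KL}(x_j\|y_j).\tag{1}$$
The softmax is $\mathrm{sm}(v)_a=e^{v_a}/\sum_be^{v_b}$. It satisfies
$$|\ln\mathrm{sm}(v)_a-\ln\mathrm{sm}(v')_a|\le2\|v-v'\|.\tag{2}$$

We take $\lambda\ge1$ rational; a smaller $\lambda$ amounts to scaling the payoffs down. We write $|G|$ for the encoding length of all input tables together with $\lambda$. Constants in $O(\cdot)$ and degrees in $\mathrm{poly}(\cdot)$ are absolute, and $\log$ is to base $2$.

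## 3 Quantal Response Equilibria

**Definition 3.1 (Response functions).** Let $\xi_1,\dots,\xi_n$ be i.i.d. with density $f$ and distribution function $\Phi$. The *response function* $\tau:\mathbb R^n\to\Delta^n$ is
$$\tau(u)_a=\Pr[u_a+\xi_a\ge u_b+\xi_b\text{ for all }b].$$
The noise has *hazard rate at most $\lambda$* if $f\le\lambda(1-\Phi)$. The *logit* case is $\Phi(y)=\exp(-e^{-\lambda y})$, for which $\tau(u)=\mathrm{sm}(\lambda u)$.

The logit noise has hazard rate at most $\lambda$. So do the exponential, Laplace and logistic distributions of scale $1/\lambda$.

**Definition 3.2 (Approximate QRE).** A profile $x$ is an *$\epsilon$-approximate QRE* if
$$|\ln x_j(a)-\ln\tau(u_j(x))_a|\le\epsilon\qquad\text{for all }j\in[m],\ a\in[n].$$
It is a *QRE* if this holds with $\epsilon=0$. In the logit case we call it an ($\epsilon$-approximate) *logit equilibrium*.

A QRE exists by Brouwer's theorem. The next proposition says what the approximation guarantees.

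**Proposition 3.3.** *Let $x$ be an $\epsilon$-approximate logit equilibrium.*

1. *It is an exact logit equilibrium of a game whose payoffs differ from those of $G$ by at most $\epsilon/\lambda$.*
2. *For every $\sigma\in[1/n,1]$, it is a weak $\frac{\ln(1/\sigma)+\epsilon}{\lambda}$-approximate $\sigma$-smooth Nash equilibrium. In particular, it is a $\frac{\ln n+\epsilon}{\lambda}$-approximate Nash equilibrium.*

### 3.1 Structure of Logit Equilibria

For $\theta=(\theta_1,\dots,\theta_m)\in\mathbb R^{mn}$, write $\mathrm{sm}(\theta)=(\mathrm{sm}(\theta_j))_{j\in[m]}$ and define
$$F(\theta)=\lambda\,u(\mathrm{sm}(\theta)),\qquad R(\theta)=\theta-F(\theta).$$
The maps $\theta\mapsto\mathrm{sm}(\theta)$ and $x\mapsto\lambda u(x)$ are inverse bijections between zeros of $R$ and logit equilibria. By (2), $\mathrm{sm}(\theta)$ is always a $2\|R(\theta)\|$-approximate logit equilibrium.

For large $\lambda$, the map $F$ need not be a contraction. However, it can expand only a bounded number of directions.

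**Lemma 3.4 (Few expanding directions).** *Let $\theta\in\mathbb R^{mn}$, let $p=\mathrm{sm}(\theta)$, and put $\|h\|_p^2=\sum_{j,a}p_j(a)h_j(a)^2$. Then*
$$\|F'(\theta)h\|\le\tfrac\lambda2\|h\|_p\qquad\text{for all }h\in\mathbb R^{mn}.$$
*Consequently, the squared singular values of $F'(\theta)$ with respect to $\|\cdot\|_p$ sum to at most $m\lambda^2/4$.*

We will treat the coordinates along the large singular directions as free parameters, and solve for the others by a contraction. Fix
$$d=\lceil3m\lambda^2\rceil,\qquad B=2m^2\lambda^2,\qquad r=\frac1{32B^2},\qquad s=\frac r{4B^2},\qquad\rho=\frac s{2B}.\tag{3}$$
None of these depends on $n$, and $B\ge8$. An *anchor* is a rational point $\theta\in[0,\lambda]^{mn}$ with $\|R(\theta)\|\le2s$.

**Lemma 3.5 (Dimension reduction).** *For every anchor $\theta$ there are rational matrices $U\in\mathbb Q^{mn\times d}$ and $W\in\mathbb Q^{d\times mn}$ of norm at most $B$, and a holomorphic map*
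$$h:\{z\in\mathbb C^d:\|z\|<s\}\to\{h\in\mathbb C^{mn}:\|h\|\le r\}$$
*that is real at real points, with the following properties. Put $\psi(z)=z-Wh(z)$.*

1. *$R(\theta+h(z))=U\psi(z)$ for all $z$.*
2. *Every real zero $\theta^\star$ of $R$ with $\|\theta^\star-\theta\|\le\rho$ equals $\theta+h(z^\star)$ for a real $z^\star$ with $\|z^\star\|\le s/2$ and $\psi(z^\star)=0$.*
3. *The map $h$ is $2B^2$-Lipschitz. The matrices $U,W$, and the value of $h$ at a rational point to accuracy $\eta$, can be computed in time polynomial in $|G|$, $\lambda$, $\log(1/\eta)$ and the encoding lengths of $\theta$ and the point.*

Thus near an anchor the equilibrium conditions are equivalent to $d$ analytic equations in $d$ unknowns.

## 4 Fictitious Play Finds Every Equilibrium

Lemma 3.5 is local, so we still need an anchor close to an equilibrium. We obtain it by letting the players learn. In Algorithm 1, each player responds noisily to the history of play, using only her own payoffs.

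> **Algorithm 1.** `FictitiousPlay`$(G,\tau,T)$
>
> 1. Set $x_j^0=\tau(0)$ for each player $j$.
> 2. For $t=1,\dots,T$:
>    - Draw an action profile $b^t\sim x^{t-1}$.
>    - For all $j$ and $a$, set $\hat u_j^t(a)=\frac1t\sum_{k\le t}A_j(a,b^k_{-j})$. Set $x_j^t=\tau(\hat u_j^t)$.
> 3. Return $x^T$.

Set $\kappa=\lambda^2/8$ in the logit case, and $\kappa=16\lambda^4$ for general noise of hazard rate at most $\lambda$.

**Theorem 4.1.** *For every game, every QRE $x^\star$ and every $T\ge1$, Algorithm 1 satisfies*
$$\Pr\left[\mathrm{KL}(x^\star\|x^T)\le\frac{2m\kappa}T\right]\ \ge\ \frac14\,(e^2T)^{-2m\kappa}.$$

The proof compares the real process with an ideal one, in which every $b^t$ is drawn from $x^\star$. The ideal process learns $x^\star$ at a rate that does not depend on $n$.

**Lemma 4.2.** *Suppose $b^1,b^2,\dots$ are drawn i.i.d. from a QRE $x^\star$, and $x^t$ is computed from them as in Algorithm 1. Then $\mathbb E\,\mathrm{KL}(x_j^\star\|x_j^t)\le\kappa/\max\{t,1\}$ for all $j$ and all $t\ge0$.*

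The same divergence measures how much the two processes differ in round $t+1$. Summing over rounds, the total divergence between them is only about $m\kappa\ln T$. An event that is likely for the ideal process therefore has inverse-polynomial probability for the real one.

**Corollary 4.3 (Fully polynomial approximation scheme).** *Let $\epsilon\in(0,1)$. Run Algorithm 1 with $T=\lceil100m^3\lambda^4\kappa/\epsilon^2\rceil$, and put $\hat x_j=\tau(u_j(x^T))$. For every QRE $x^\star$, the following holds with probability at least $(m\lambda/\epsilon)^{-O(m\kappa)}$: the profile $\hat x$ is an $\epsilon/2$-approximate QRE, and each of its probabilities is within a factor $e^{\pm\epsilon/2}$ of the corresponding probability in $x^\star$.*

*Hence restarting until $\hat x$ satisfies Definition 3.2 takes $(m\lambda/\epsilon)^{O(m\kappa)}$ runs in expectation.*

For the logit case we record the form needed later. Put
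$$T_0=\lceil2m\lambda^4/\rho^2\rceil,\qquad\pi=\tfrac14(e^2T_0)^{-m\lambda^2/4}=(m\lambda)^{-O(m\lambda^2)}.$$

**Corollary 4.4.** *For every real zero $\theta^\star$ of $R$,*
$$\Pr\big[\|\lambda u(x^{T_0})-\theta^\star\|\le\rho/4\big]\ge\pi.\tag{4}$$
*Moreover, there are at most $1/\pi$ anchors such that every real zero of $R$ is within $\rho$ of one of them.*

Together with Lemma 3.5, this shows that all logit equilibria of a game lie on $(m\lambda)^{O(m\lambda^2)}$ analytic patches of dimension at most $d$, however many actions the game has.

## 5 Efficient Algorithms for Finding Logit Equilibria

We now state the main result. The table $A_0$ below is an arbitrary objective, such as the average of the players' payoffs.

**Theorem 5.1 (Polynomial-time algorithm for logit equilibrium).** *Given a game $G$, a rational table $A_0:[n]^m\to[0,1]$, and parameters $\lambda\ge1$ and $\epsilon,\delta\in(0,1)$, Algorithm 2 runs in time*
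$$(m\lambda\log(2/\epsilon))^{O(m\lambda^2)}\cdot\mathrm{poly}(|G|)\cdot\log(2/\delta).$$
*With probability at least $1-\delta$, it returns a rational $\epsilon$-approximate logit equilibrium $\hat x$ with*
$$A_0(\hat x)\ \ge\ \max\{A_0(x^\star):x^\star\text{ is a logit equilibrium of }G\}-\epsilon.$$
*The same output can be computed deterministically in time $n^{\mathrm{poly}(m\lambda)}(\log(2/\epsilon))^{O(m\lambda^2)}\mathrm{poly}(|G|)$.*

For fixed $m$ and $\lambda$, both bounds are polynomial in the input length and in the number of bits of precision. Since $y^k\le k^ke^y$, the randomized bound for constant $\delta$ is also at most $(m\lambda)^{O(m\lambda^2)}\mathrm{poly}(|G|)/\epsilon$. So at inverse-polynomial error, the degree of the polynomial does not depend on $m$ or $\lambda$.

The remaining ingredient is a solver for the reduced equations $\psi(z)=0$. A grid search would cost $(1/\epsilon)^d$. Because $\psi$ is holomorphic, polynomials of degree $O(\log(1/\epsilon))$ approximate it well enough. Polynomial inequalities in $d$ variables can be solved in time polynomial in their degree.

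**Lemma 5.2 (Local solver).** *There is a deterministic procedure `LocalSolve`$(\theta,\epsilon)$ which, given an anchor $\theta$, either reports failure or returns a rational $\epsilon$-approximate logit equilibrium $\hat x$ with $O(\lambda+\log(mn/\epsilon))$ bits per probability. If $R$ has a real zero $\theta^\star$ with $\|\theta^\star-\theta\|\le\rho$, it does not fail, and $A_0(\hat x)\ge A_0(\mathrm{sm}(\theta^\star))-\epsilon$. Its running time is $(m\lambda\log(2/\epsilon))^{O(m\lambda^2)}$ times a polynomial in $|G|$ and the encoding length of $\theta$.*

> **Algorithm 2.** `LogitEquilibrium`$(G,A_0,\lambda,\epsilon,\delta)$
>
> 1. Repeat $\lceil(2/\pi)\ln(1/\delta)\rceil$ times:
>    - Run `FictitiousPlay` with the logit response for $T_0$ rounds.
>    - Compute a rational $\theta\in[0,\lambda]^{mn}$ within $\rho/2$ of $\lambda u(x^{T_0})$.
>    - Estimate $\|R(\theta)\|$ to accuracy $s/2$. If the estimate is at most $3s/2$, call `LocalSolve`$(\theta,\epsilon)$ and record any profile it returns.
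> 2. Return a recorded profile with the largest value of $A_0$, if there is one.

Backward induction carries the theorem over to Markov games, a standard model of multi-agent reinforcement learning.

**Corollary 5.3 (Markov games).** *Consider a finite-horizon Markov game, given by explicit rational tables for each step, in which every player's total reward from any step and state lies in $[0,1]$. Within the time bounds of Theorem 5.1, one can compute a Markov policy with the following property. At every step and state, it plays an $\epsilon$-approximate logit equilibrium of the game whose payoffs are the immediate reward plus the policy's expected future reward.*

## 6 Hardness Results for Logit Equilibria

The lower bounds follow from known results on Nash equilibria through Proposition 3.3. ETH for PPAD states that End-of-Line instances of length $\ell$ require time $2^{\tilde\Omega(\ell)}$. We take it to cover randomized algorithms. As noted in [DLWZ26], the recently announced subexponential algorithms for 3-SAT do not directly contradict this hypothesis.

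Under the hypothesis, Rubinstein [Rub16, Theorem 1.2] shows that there is a constant $\gamma_0>0$ such that finding a $\gamma_0$-approximate Nash equilibrium of a two-player game takes time $n^{\log^{1-o(1)}n}$.

**Theorem 6.1.** *Assume ETH for PPAD and fix $c>0$. Consider the problem of finding a $\frac12$-approximate logit equilibrium of a two-player game.*

1. *It cannot be solved in time $2^{O(\lambda^{2-c})}\mathrm{poly}(|G|)$.*
2. *It cannot be solved in polynomial time on all instances with $\lambda\le(\ln n)^{1/2+c}$.*

Conversely, for $m=2$ and $\epsilon=1/\mathrm{poly}(n)$, Theorem 5.1 gives polynomial time whenever $\lambda=O(\sqrt{\log n/\log\log n})$.

**Remark 6.2 (Number of players).** For some constant $\gamma_1\in(0,1)$, finding a $\gamma_1$-approximate Nash equilibrium of an $m$-player two-action game requires $2^{\Omega(m)}$ payoff queries [Rub16]. By Proposition 3.3, the same holds for $\frac12$-approximate logit equilibria at the constant value $\lambda=\lceil2/\gamma_1\rceil$.

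## 7 Discussion and Open Problems

At any fixed level of rationality, logit equilibrium is tractable in general-sum games with a fixed number of players. Several questions remain.

- **Distance to an exact equilibrium.** As is usual for PPAD problems, Theorem 5.1 controls the error in the equilibrium conditions. In a degenerate game, its output need not be close to an exact equilibrium. Can such a point be found in polynomial time?
- **Dependence on precision.** Can the running time be made $g(m,\lambda)\cdot\mathrm{poly}(|G|,\log(1/\epsilon))$ for some function $g$?
- **Derandomization.** Is there a deterministic algorithm that matches the randomized bound?
- **Other noise distributions.** Which distributions besides the logit one allow exponential precision? Gaussian noise has unbounded hazard rate, so even an approximation scheme for it does not follow from our results.

## A Proofs from Section 3

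### A.1 Proof of Proposition 3.3

Let $q_j=\mathrm{sm}(\lambda u_j(x))$. For part 1, add $\lambda^{-1}\ln(x_j(a)/q_j(a))$ to player $j$'s payoff whenever she plays $a$. Her logit response to $x$ becomes $x_j$.

For part 2, let $\mu$ be uniform on $[n]$ and put $V(y)=\langle y,u_j(x)\rangle-\mathrm{KL}(y\|\mu)/\lambda$. Direct substitution gives $V(y)=V(q_j)-\mathrm{KL}(y\|q_j)/\lambda$. Since $\mathrm{KL}(x_j\|q_j)\le\epsilon$, we get $V(y)\le V(x_j)+\epsilon/\lambda$ for every $y$. Hence
$$\langle y-x_j,u_j(x)\rangle\le\frac{\mathrm{KL}(y\|\mu)+\epsilon}\lambda.$$
If $\max_ay(a)\le1/(\sigma n)$, then $\mathrm{KL}(y\|\mu)\le\ln(1/\sigma)$. ∎

### A.2 Proof of Lemma 3.4

Let $J=F'(\theta)$ and $\bar h_i=h_i-\mathbb E_{p_i}h_i$. The derivative of $\mathrm{sm}(\theta_i)_a$ in the direction $h_i$ is $p_i(a)\bar h_i(a)$. Since each $\bar h_i$ has mean zero,
$$(Jh)_{j,a}=\lambda\,\mathbb E_{b\sim p}\Big[\big(A_j(a,b_{-j})-\tfrac12\big)\sum_{i\ne j}\bar h_i(b_i)\Big].$$
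The variables $\bar h_i(b_i)$ are independent, so their sum has second moment at most $\|h\|_p^2$. Cauchy–Schwarz gives $|(Jh)_{j,a}|\le\frac\lambda2\|h\|_p$.

Let $S=\mathrm{diag}(\sqrt{p_j(a)})$ and $C=SJS^{-1}$. Then $\|h\|_p=\|Sh\|_2$, so the singular values in question are those of $C$. Row $(j,a)$ of $C$ has Euclidean norm at most $\frac\lambda2\sqrt{p_j(a)}$. Summing over rows gives $\|C\|_F^2\le m\lambda^2/4$. ∎

### A.3 Proof of Lemma 3.5

We first bound $F$ on a complex neighborhood whose size does not depend on $n$.

**Lemma A.1.** *Let $\theta\in\mathbb R^{mn}$ and $A:[n]^m\to[0,1]$.*

1. *The function $h\mapsto A(\mathrm{sm}(\theta+h))$ is holomorphic near $\{h\in\mathbb C^{mn}:\|h\|\le1/m\}$, and has modulus at most $2$ on this set.*
2. *For complex $h$ with $\|h\|\le1/(2m)$, we have $\|F'(\theta+h)-F'(\theta)\|\le8B\|h\|$.*
3. *On $\mathbb R^{mn}$, the maps $F$ and $A\circ\mathrm{sm}$ are $B$-Lipschitz, and $R$ is $2B$-Lipschitz.*

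*Proof.* If $\|h\|\le1/m$, then
$$\mathrm{Re}\sum_ae^{\theta_j(a)+h_j(a)}\ge\cos(1/m)\sum_a\big|e^{\theta_j(a)+h_j(a)}\big|>0.$$
So $\mathrm{sm}(\theta_j+h_j)$ is holomorphic, with $\ell_1$ norm at most $1/\cos(1/m)$. Since $\cos^m(1/m)\ge(1-\frac1{2m^2})^m\ge\frac12$, part 1 follows.

Each coordinate of $F$ is $\lambda$ times a function of this kind. Cauchy's estimate on discs of radius $1/(2m)$ gives $\|F'(\theta+h)\|\le4m\lambda$ whenever $\|h\|\le1/(2m)$. Thus $F'(\theta+h)-F'(\theta)$ has norm at most $8m\lambda$ on this ball and vanishes at $h=0$. Apply the Schwarz lemma on the complex line through $h$, to each coordinate of this matrix applied to a unit vector. It gives the bound $16m^2\lambda\|h\|\le8B\|h\|$, which is part 2.

At real points, Cauchy's estimate gives the Lipschitz constants $4m\lambda\le B$ for $F$ and $4m\le B$ for $A\circ\mathrm{sm}$. This proves part 3. ∎

Next we remove the expanding directions from the Jacobian.

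**Lemma A.2.** *Let $\theta\in[0,\lambda]^{mn}$ be rational and let $J=F'(\theta)$. In time polynomial in $|G|$, $\lambda$ and the encoding length of $\theta$, one can compute rational matrices $U,W,M$, of sizes $mn\times d$, $d\times mn$ and $mn\times mn$, such that*
$$\|U\|,\|W\|,\|M\|\le B,\qquad\|I-M(I-J+UW)\|\le\tfrac14.$$
*In particular, $M$ is invertible.*

*Proof.* Use $p,S,C$ from Section A.2. Take an orthogonal matrix $V$ and a diagonal matrix $\Sigma$ with $\|C^\top C-V\Sigma V^\top\|_2\le1/32$. Keep the columns $v_k$ of $V$ with $\Sigma_{kk}>1/8$.

Each kept column has $\|Cv_k\|_2^2\ge3/32$. By Lemma 3.4, there are at most $\frac83m\lambda^2\le d$ of them. Every $v$ orthogonal to the kept columns satisfies $\|Cv\|_2^2\le\frac5{32}\|v\|_2^2\le\frac14\|v\|_2^2$.

Let $V_1$ consist of the kept columns, padded with zero columns to width $d$. Define
$$U_0=JS^{-1}V_1,\qquad W_0=V_1^\top S,\qquad E=J-U_0W_0=JS^{-1}(I-V_1V_1^\top)S.$$
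The previous paragraph gives $\|Eh\|_p\le\frac12\|h\|_p$, and Lemma 3.4 gives $\|Eh\|\le\frac\lambda2\|h\|_p$. So the inverse
$$M_0=(I-E)^{-1}=I+E(I-E)^{-1}$$
exists. Using $\|h\|_p\le\sqrt m\,\|h\|$ and $d\le4m\lambda^2$, we obtain
$$\|M_0\|\le1+\lambda\sqrt m,\qquad\|W_0\|\le\sqrt m,\qquad\|U_0\|\le\tfrac\lambda2\sqrt d\le\lambda^2\sqrt m.$$
All three bounds are at most $B/2$, and $M_0(I-J+U_0W_0)=I$.

Let $U,W,M$ be rational matrices within $\eta=1/(12B^2)$ of $U_0,W_0,M_0$ in norm. Their norms are at most $B$. Since $\|J\|\le B$,
$$\|I-M(I-J+UW)\|\le\eta(1+B+B^2)+\tfrac B2\cdot2B\eta\le\tfrac14.$$

It remains to compute them. Because $\theta\in[0,\lambda]^{mn}$, the diagonal entries of $S$ lie between $(ne^\lambda)^{-1/2}$ and $1$. Also $\|M_0\|\le B$. So it suffices to know $S$, $J$ and $V$ to $O(\lambda+\log(mn))$ bits. Jacobi's method [GVL13, Chapter 8] produces $\Sigma$, and a suitable $V$ to this accuracy, in polynomial time. ∎

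*Proof of Lemma 3.5.* Take $U,W,M$ from Lemma A.2. For complex $z$ with $\|z\|<s$, define a map on the complex ball $\|h\|\le r$ by
$$\Gamma_z(h)=h-M\big(R(\theta+h)+U(Wh-z)\big).$$
Its derivative is
$$\Gamma_z'(h)=\big[I-M(I-J+UW)\big]+M\big(F'(\theta+h)-J\big).$$
By Lemmas A.1 and A.2, this has norm at most $\frac14+8B^2r=\frac12$. Since $\theta$ is an anchor,
$$\|\Gamma_z(0)\|\le B(2s+Bs)\le2B^2s=r/2.$$
So $\Gamma_z$ maps the ball into itself and is a $\frac12$-contraction. Let $h(z)$ be its unique fixed point. The iterates of $\Gamma_z$ from $0$ are holomorphic in $z$, are real for real $z$, and converge uniformly. Hence $h$ is holomorphic and is real at real points.

*Part 1.* Since $M$ is invertible, the fixed-point equation says that $R(\theta+h(z))=U(z-Wh(z))$.

*Part 2.* Put $h^\star=\theta^\star-\theta$ and $z^\star=Wh^\star$. Then $\|z^\star\|\le B\rho=s/2$, $\|h^\star\|\le r$, and $\Gamma_{z^\star}(h^\star)=h^\star$. By uniqueness, $h(z^\star)=h^\star$, and so $\psi(z^\star)=0$.

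*Part 3.* The inequality
$$\|h(z)-h(z')\|\le\tfrac12\|h(z)-h(z')\|+B^2\|z-z'\|$$
gives the Lipschitz bound. To evaluate $h(z)$, iterate $\Gamma_z$ with error at most $\eta/4$ per step, and clip each coordinate to $[-r,r]$. Clipping does not increase the distance to $h(z)$. After $O(\log(2/\eta))$ steps the error is at most $\eta$. Each step evaluates $F$ to polynomially many bits, which takes polynomial time. ∎

## B Proofs from Section 4

### B.1 Proof of Lemma 4.2

Fix $j$. Write $p=x_j^\star$ and $u^\star=u_j(x^\star)$, so that $p=\tau(u^\star)$. Put $v=\hat u_j^t-u^\star$, where $\hat u_j^0=0$. Then $\|v\|\le1$ and $x_j^t=\tau(u^\star+v)$. For $t\ge1$, each $\hat u_j^t(a)$ is an average of $t$ independent $[0,1]$-valued variables with mean $u^\star_a$.

**The logit case.** Here $x_j^t(a)$ is proportional to $p_ae^{\lambda v_a}$, so
$$\mathrm{KL}(p\|x_j^t)=\ln\sum_ap_ae^{\lambda v_a}-\lambda\sum_ap_av_a.$$
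For $t=0$, the entries of $v$ lie in $[-1,0]$, and Hoeffding's lemma bounds this by $\lambda^2/8$. For $t\ge1$, the second term has mean zero, and Hoeffding's lemma gives $\mathbb Ee^{\lambda v_a}\le e^{\lambda^2/(8t)}$. By Jensen's inequality, the first term has mean at most $\lambda^2/(8t)$.

**Bounded hazard rate.** We use two estimates on the response function.

**Lemma B.1.** *If the hazard rate is at most $\lambda$, then $\tau$ is positive and continuously differentiable. For all $u,v\in\mathbb R^n$,*
$$|\ln\tau(u+v)_a-\ln\tau(u)_a|\le2\lambda\|v\|,\qquad\sum_a\frac{(\tau'(u)v)_a^2}{\tau(u)_a}\le4\lambda^2\sum_a\tau(u)_av_a^2.$$

*Proof.* The hazard condition implies that $f\le\lambda$ and that $\Phi<1$ everywhere. The latter makes $\tau$ positive. For $a\ne b$, let
$$w_{ab}=w_{ba}=\int f(y-u_a)f(y-u_b)\prod_{c\ne a,b}\Phi(y-u_c)\,dy,$$
and put $w_{aa}=0$. These are continuous in $u$, because $f$ is bounded and integrable. Let $g$ be the density of $\max_{b\ne a}(u_b+\xi_b)$. Then
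$$\tau_a=\int f(y-u_a)\prod_{c\ne a}\Phi(y-u_c)\,dy=\int(1-\Phi(y-u_a))\,g(y)\,dy.$$
Differentiating the first expression gives $\partial_b\tau_a=-w_{ab}$ for $b\ne a$. Differentiating the second gives
$$\partial_a\tau_a=\int f(y-u_a)g(y)\,dy=\sum_bw_{ab},$$
and the hazard condition bounds this by $\lambda\tau_a$.

Hence $(\tau'v)_a=\sum_bw_{ab}(v_a-v_b)$ has absolute value at most $2\lambda\tau_a\|v\|$. Integrating along a segment proves the first estimate. For the second, Cauchy–Schwarz and the symmetry of $w$ give
$$\sum_a\frac{(\tau'v)_a^2}{\tau_a}\le\lambda\sum_{a,b}w_{ab}(v_a-v_b)^2\le4\lambda\sum_av_a^2\sum_bw_{ab}\le4\lambda^2\sum_a\tau_av_a^2.\qquad∎$$

For $t=0$, the first estimate gives $\mathrm{KL}(p\|x_j^0)\le2\lambda\le\kappa$. Now let $t\ge1$, and put $q^\alpha=\tau(u^\star+\alpha v)$ for $\alpha\in[0,1]$. Integrate the derivative of $\sqrt{q^\alpha}$, then apply Cauchy–Schwarz and the second estimate. This gives
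$$\sum_a\big(\sqrt{p_a}-\sqrt{q_a^1}\big)^2\le\lambda^2\max_\alpha\sum_aq_a^\alpha v_a^2.$$
The first estimate gives $\mathrm{KL}(q^\alpha\|p)\le2\lambda$. By the variational formula for KL divergence, for every $\alpha$,
$$t\sum_aq_a^\alpha v_a^2\le2\lambda+\ln\sum_ap_ae^{tv_a^2}.$$
Hoeffding's inequality gives $\Pr[tv_a^2>y]\le2e^{-2y}$, so $\mathbb Ee^{tv_a^2}\le3$. By Jensen's inequality, the right side above has mean at most $2\lambda+\ln3\le4\lambda$.

Finally, if $p\le e^Kq$ pointwise, then $\mathrm{KL}(p\|q)\le(2+K)\sum_a(\sqrt{p_a}-\sqrt{q_a})^2$ [BM98]. This follows from the scalar inequality $y\ln y-y+1\le(2+\max\{\ln y,0\})(\sqrt y-1)^2$. Taking $K=2\lambda$ and $q=q^1=x_j^t$, we obtain
$$\mathbb E\,\mathrm{KL}(p\|x_j^t)\le(2+2\lambda)\cdot\lambda^2\cdot\frac{4\lambda}t\le\frac{16\lambda^4}t.\qquad∎$$

### B.2 Proof of Theorem 4.1

Let $P$ be the law of $(b^1,\dots,b^T)$ in Algorithm 1, and let $Q$ be the law of $T$ independent draws from $x^\star$. Under both laws, $x^t$ is the same function of $b^1,\dots,b^t$. The chain rule and Lemma 4.2 give
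$$\mathrm{KL}(Q\|P)=\sum_{t=0}^{T-1}\mathbb E_Q\,\mathrm{KL}(x^\star\|x^t)\le m\kappa\Big(1+\sum_{t=1}^{T-1}\frac1t\Big)\le m\kappa(2+\ln T).$$
Let $\mathcal E$ be the event $\mathrm{KL}(x^\star\|x^T)\le2m\kappa/T$. Lemma 4.2 and Markov's inequality give $Q(\mathcal E)\ge\frac12$. Data processing, applied to the indicator of $\mathcal E$, gives
$$\mathrm{KL}(Q\|P)\ge Q(\mathcal E)\ln\frac1{P(\mathcal E)}-\ln2.$$
Therefore $\ln(1/P(\mathcal E))\le2m\kappa(2+\ln T)+2\ln2$, as claimed. ∎

### B.3 Proofs of Corollaries 4.3 and 4.4

*Proof of Corollary 4.3.* Put $\eta=\sqrt{m\kappa/T}\le\epsilon/(10m\lambda^2)$. On the event of Theorem 4.1, inequality (1) gives $\|u(x^T)-u(x^\star)\|\le\eta$. By Lemma B.1,
$$|\ln\hat x_j(a)-\ln x_j^\star(a)|\le2\lambda\eta\qquad\text{for all }j,a.$$
It follows that $\mathrm{TV}(\hat x_j,x_j^\star)\le2\lambda\eta$ for each $j$, and so $\|u(\hat x)-u(x^\star)\|\le2m\lambda\eta$. Applying Lemma B.1 again,
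$$|\ln\hat x_j(a)-\ln\tau(u_j(\hat x))_a|\le2\lambda\eta+4m\lambda^2\eta\le5m\lambda^2\eta\le\epsilon/2.$$
The event has probability at least $\frac14(e^2T)^{-2m\kappa}=(m\lambda/\epsilon)^{-O(m\kappa)}$. ∎

*Proof of Corollary 4.4.* Apply Theorem 4.1 to $x^\star=\mathrm{sm}(\theta^\star)$. On its event, (1) gives
$$\|\lambda u(x^{T_0})-\theta^\star\|\le\lambda^2\sqrt{m/(8T_0)}\le\rho/4,$$
which proves (4).

Take a maximal set of real zeros of $R$ with pairwise distances greater than $\rho/2$. The events in (4) for these zeros are disjoint, so there are at most $1/\pi$ of them. Replace each by a rational point of $[0,\lambda]^{mn}$ within $\rho/2$ of it. These points are anchors because $R$ is $2B$-Lipschitz, and every real zero is within $\rho$ of one of them. ∎

## C Proofs from Section 5

Let $Z=[-s/2,s/2]^d$. We first replace holomorphic functions on $Z$ by rational polynomials.

**Lemma C.1.** *Let $g$ be holomorphic on $\{z\in\mathbb C^d:\|z\|<s\}$, real at real points, and of modulus at most $2$. Let $D\ge1$ and $\eta=2^{-D}$. From rational approximations of $g$ to accuracy $\eta$ at $(2dD^2+1)^d$ points of $Z$, one can compute a rational polynomial $q$ of degree at most $D$ with $|q-g|\le14\eta$ on $Z$. The time is $(dD)^{O(d)}\mathrm{poly}(|G|)$.*

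*Proof.* For $z\in Z$, the function $t\mapsto g(tz)$ is holomorphic and bounded by $2$ on $|t|<2$. Its $k$th Taylor coefficient is at most $2^{1-k}$ in modulus. So the degree-$D$ Taylor polynomial $q^\star$ of $g$ at $0$, which has real coefficients, satisfies $|g-q^\star|\le2\eta$ on $Z$.

Let $Z'\subset Z$ be the grid with $2dD^2+1$ equally spaced points on each axis. Let $q$ be any real polynomial of degree at most $D$. By the Markov brothers' inequality, each partial derivative of $q$ is at most $(2D^2/s)\max_Z|q|$ in absolute value on $Z$. Every point of $Z$ is within $s/(4dD^2)$ of a grid point in each coordinate. Hence $\max_Z|q|\le\max_{Z'}|q|+\frac12\max_Z|q|$, that is,
$$\max_Z|q|\le2\max_{Z'}|q|.\tag{5}$$

Let $\tilde g$ denote the approximate values on $Z'$. The conditions $|q-\tilde g|\le3\eta$ on $Z'$ form a rational linear program in the coefficients of $q$. It is feasible, because $q^\star$ satisfies it. It has $(dD)^{O(d)}$ variables and constraints, so a rational solution can be found in the stated time.

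Any solution satisfies $|q-q^\star|\le6\eta$ on $Z'$. By (5), $|q-q^\star|\le12\eta$ on $Z$, and so $|q-g|\le14\eta$ on $Z$. ∎

We also use the following decision procedure.

**Theorem C.2 ([Ren92]).** *Whether $k\ge2$ polynomial inequalities of degree at most $D$ in $d$ real variables, with integer coefficients of at most $\beta$ bits, have a common solution can be decided deterministically in time $(kD)^{O(d)}\mathrm{poly}(\beta)$.*

*Proof of Lemma 5.2.* Put $D=\lceil\log(64B/\epsilon)\rceil$ and $\eta=2^{-D}$. Take $h$ and $\psi$ from Lemma 3.5, and let $g_0(z)=A_0(\mathrm{sm}(\theta+h(z)))$.

Each $\psi_k$ has modulus at most $s+Br\le1$, and $|g_0|\le2$ by Lemma A.1. All these functions can be evaluated efficiently by Lemma 3.5. So Lemma C.1 gives polynomials $q_0,q_1,\dots,q_d$ that are within $14\eta$ of $g_0,\psi_1,\dots,\psi_d$ on $Z$. Let
$$Y=\{z\in Z:|q_k(z)|\le14\eta\text{ for }k=1,\dots,d\}.$$
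The procedure answers each emptiness question below with Theorem C.2, after clearing denominators.

1. If $Y$ is empty, report failure.
2. On $Y$, the values of $q_0$ lie in $[-1,2]$. By binary search, find a rational $\gamma\ge\max_Yq_0-\eta$ such that $Y'=\{z\in Y:q_0(z)\ge\gamma\}$ is nonempty.
3. Repeatedly halve $Z$ along the coordinate axes, keeping a closed box that meets $Y'$, until all sides are at most $\eta/(4B^2)$. Let $\hat z$ be the center of the box.
4. Compute $\hat h$ within $\eta/2$ of $h(\hat z)$.
5. Return a rational profile $\hat x$ whose probabilities are within a factor $e^{\pm\eta}$ of those of $\mathrm{sm}(\theta+\hat h)$. To obtain it, round the exponentials to $O(\lambda+D)$ bits and normalize exactly.

*The output is an approximate equilibrium.* Let $z$ be a point of $Y'$ in the final box. Since $h$ is $2B^2$-Lipschitz, $\|\hat h-h(z)\|\le\eta$. Hence $\hat x=\mathrm{sm}(\theta')$ for some $\theta'$ within $2\eta$ of $\theta+h(z)$. Because $z\in Y$, we have $\|\psi(z)\|\le28\eta$. Lemma 3.5(1) and Lemma A.1(3) then give
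$$\|R(\theta')\|\le28B\eta+4B\eta=32B\eta.$$
So $\hat x$ is a $64B\eta$-approximate logit equilibrium, and $64B\eta\le\epsilon$.

*The procedure succeeds near an equilibrium.* Suppose $\theta^\star$ is a real zero of $R$ within $\rho$ of $\theta$, and take $z^\star\in Z$ from Lemma 3.5(2). Since $\psi(z^\star)=0$, we have $z^\star\in Y$, so the procedure does not fail. Moreover $\gamma\ge q_0(z^\star)-\eta\ge A_0(\mathrm{sm}(\theta^\star))-15\eta$. Therefore
$$A_0(\hat x)\ge g_0(z)-2B\eta\ge\gamma-14\eta-2B\eta\ge A_0(\mathrm{sm}(\theta^\star))-\epsilon.$$

*Running time.* There are $\mathrm{poly}(d,D)$ calls to Theorem C.2. Each involves $O(d)$ inequalities of degree at most $D$, whose coefficient lengths are bounded by the time taken to compute the $q_k$. The total is $(dD)^{O(d)}$ times a polynomial in $|G|$ and the encoding length of $\theta$. Since $d=O(m\lambda^2)$ and $D=O(\log(m\lambda/\epsilon))$, this is the claimed bound. ∎

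*Proof of Theorem 5.1.* A point that passes the test in Algorithm 2 has $\|R(\theta)\|\le2s$, so it is an anchor. By Lemma 5.2, every recorded profile is an $\epsilon$-approximate logit equilibrium.

The set of logit equilibria is nonempty and compact. Let $x^\star$ maximize $A_0$ over it, and put $\theta^\star=\lambda u(x^\star)$. We simulate each of the $mT_0$ draws of a run to total variation error $\pi/(2mT_0)$. This needs $O(\log(nmT_0/\pi))$ bits of precision. By (4), each run then gives $\|\theta-\theta^\star\|\le\rho$ with probability at least $\pi/2$.

In such a run, $\|R(\theta)\|\le2B\rho=s$, so the test is passed. `LocalSolve` then returns a profile of value at least $A_0(x^\star)-\epsilon$. The probability that no such run occurs is at most $(1-\pi/2)^{(2/\pi)\ln(1/\delta)}\le\delta$.

Each run takes $\mathrm{poly}(|G|,\lambda)$ time apart from `LocalSolve`. Since $1/\pi=(m\lambda)^{O(m\lambda^2)}$, the randomized bound follows from Lemma 5.2.

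For the deterministic algorithm, replace the random runs by all $n^{mT_0}$ possible histories $(b^1,\dots,b^{T_0})$. The event in (4) has positive probability, so it contains at least one of them. Finally, $T_0=\mathrm{poly}(m\lambda)$. ∎

*Proof of Corollary 5.3.* Process the steps from last to first. Once the policy at later steps is fixed, the expected future rewards are known rational numbers. Each state then defines a game with payoffs in $[0,1]$, to which we apply Theorem 5.1. In the randomized case, divide $\delta$ by the number of step–state pairs.

By Lemma 5.2, the length of each computed probability does not depend on the length of these payoffs. So the length of a common denominator for the future rewards grows by only an additive polynomial amount at each step. ∎

## D Proofs from Section 6

*Proof of Theorem 6.1.* We may assume $c<1/2$. Given a two-player game with $n_0$ actions, let $\lambda=\lceil(\ln n_0+1)/\gamma_0\rceil$. By Proposition 3.3, a $\frac12$-approximate logit equilibrium is a $\gamma_0$-approximate Nash equilibrium. An algorithm as in part 1 would find one in time $2^{O(\log^{2-c}n_0)}$, contradicting Rubinstein's bound.

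For part 2, replace each action by $k$ identical copies. Choose $k$ so that $n=kn_0$ satisfies
$$(\ln n)^{1/2+c}\ge\lambda\qquad\text{and}\qquad\ln n=O\big(\log^{2/(1+2c)}n_0\big).$$
Given a $\frac12$-approximate logit equilibrium of the enlarged game, sum the probabilities of the copies of each action. This preserves expected payoffs. The logit response in the enlarged game splits each original response probability equally among its $k$ copies. So the result is a $\frac12$-approximate logit equilibrium of the original game.

A polynomial-time algorithm for the enlarged game would therefore find a $\gamma_0$-approximate Nash equilibrium in time $2^{O(\log^{2/(1+2c)}n_0)}$. Since $2/(1+2c)<2$, this again contradicts Rubinstein's bound. ∎
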